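\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Stable Algorithms Cannot Find Frozen Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solution of a random constraint satisfaction problem (CSP) is frozen if a constant fraction of its variables can be changed only together with many other variables. Over a wide range of densities almost all solutions are frozen, yet the solutions that algorithms return never seem to be. The freezing conjecture of statistical physics asserts that efficient algorithms cannot find frozen solutions, algebraic methods such as Gaussian elimination aside. The closest rigorous result concerns isolated solutions of the binary perceptron, and it bounds the success probability of a stable algorithm by about $0.84$.

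We prove the conjecture for stable algorithms. In every nontrivial random CSP of bounded arity, and at every density, a stable algorithm finds a frozen solution with probability $o(1)$. The class contains all polynomials of degree $o(n)$, and this range is optimal. Following a principle introduced by Yu and Zadik for estimation, we derive the lower bound from an information-theoretic discontinuity. Once a large constant number of constraints is resampled, every estimator misses the frozen solutions of the original instance by $\Omega(n)$, with probability close to one.

Two further results follow. For every $k\ge3$, the threshold of stable and low-degree algorithms for random $k$-XORSAT is exactly the $2$-core threshold, and the same holds for random uniquely extendible CSPs, a family with NP-complete members. For the binary perceptron, we lower the bound $0.84$ to $o(1)$, and we show that a solution found by a polynomial of degree $D\le n/\log^5n$ has $\exp(\widetilde\Omega(\sqrt{n/D}))$ other solutions at distance $o(n)$.
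\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Random constraint satisfaction problems, such as random $k$-SAT, graph coloring and the binary perceptron, remain satisfiable at densities where no efficient algorithm is known to solve them. A long line of work seeks to explain this gap through the geometry of the set of solutions. The clustering of typical solutions does not suffice as an explanation, because simple algorithms often keep working after it has set in. A finer explanation is based on \emph{freezing}.

A variable is frozen in a given solution if every solution that assigns it another value is far away. A solution is frozen if this holds for a constant fraction of its variables. Typical solutions are known to freeze well below the satisfiability threshold in several models \cite{AC08,Mol18}, and in the perceptron they are even isolated \cite{PX21,ALS21,GL26}. In experiments, however, algorithms return unfrozen solutions, even at densities where these are exponentially rare \cite{MMW07,ZK07,BILSZ15}. This led to the \emph{freezing conjecture} \cite{ZK07,ZM08,BDSZ16}: frozen solutions are algorithmically out of reach, so an algorithm can succeed only while unfrozen ones exist. Recent accounts still list it as a conjecture \cite{GL26,ZP26}.

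The conjecture has to be read relative to a class of algorithms. For all polynomial-time algorithms it is false, since Gaussian elimination finds frozen solutions of XORSAT, and for NP-complete problems it would imply $\mathrm{P}\neq\mathrm{NP}$. The standard class for such questions is that of stable algorithms, which contains local algorithms and low-degree polynomials. Lower bounds for this class usually rest on the Overlap Gap Property (OGP), see e.g.\ \cite{GS14,GJW24,BH21}. These bounds exclude all solutions above some density, typically for large arity or degree. They do not tell us which solutions an algorithm finds at a density where it succeeds.

Two recent works do exclude a particular type of solution. Huang and Sellke \cite{HS25} show that low-degree polynomials do not find stable local optima of spin glasses. Closest to our question, Gong, Huang, Li and Sellke \cite{GHLS26} study isolated solutions of the binary perceptron. They prove that a stable algorithm, for instance a polynomial of degree $o(n/\log n)$, locates one with probability at most $(3\sqrt{17}-9)/4+o(1)\approx0.84$. They obtain the bound $o(1)$ under the extra hypothesis that the algorithm finds some solution with probability $1-o(1)$. Their proof uses a Gaussian correlation inequality, and we know of no analogue for sparse CSPs. Even for random $k$-XORSAT, where every solution freezes at the $2$-core threshold \cite{IKKM15,AM15}, failure above that threshold has been proved only for certain sequential local algorithms \cite{Yun24}.

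Our approach comes from statistical estimation. Yu and Zadik \cite{YZ26} observed that if the minimum mean-squared error (MMSE) jumps when a little noise is added to the input, then no stable algorithm can be optimal. The reason is that such an algorithm would work equally well on the noisy input. Their principle moves the whole burden of proof to an information-theoretic statement, in which no algorithm appears. We show that it also applies to search problems, which have no planted signal, and that freezing produces the required jump.

\subsection{Contributions}

Let $\Sigma$ be a finite alphabet of size $q\ge2$. An instance $\Phi=(c_1,\dots,c_m)$ consists of $m=\lceil\alpha n\rceil$ independent and identically distributed constraints on assignments $x\in\Sigma^n$, where $\alpha>0$ is fixed. We write $x\in c$ if $x$ satisfies $c$. We identify $x$ with the vector $(\one\{x_i=\sigma\}/\sqrt2)_{i,\sigma}$, so that $\|x-y\|^2$ is the Hamming distance between $x$ and $y$. The words distance and diameter always refer to Hamming distance.

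An algorithm $\A$ maps an instance, and possibly an independent random seed, to a point of $\R^{n\times\Sigma}$. It \emph{$r$-locates} an assignment $x$ if $\|\A(\Phi)-x\|^2\le r$. Our lower bounds therefore allow the output to be rounded and repaired afterwards.

For $1\le K\le m$, the noise operator $T_K$ picks a uniformly random set $I\subseteq[m]$ of size $K$ and replaces the constraints in $I$ by independent copies. Whenever we compare two runs of an algorithm, they use the same seed.

\begin{definition}[Stable algorithm]
An algorithm $\A$ is \emph{$(K,r,\delta)$-stable} if
\[
\PP\big(\|\A(\Phi)-\A(T_K\Phi)\|^2>r\big)\le\delta .
\]
It is \emph{stable at scale $\ell=\ell_n\in[1,n]$} if $\|\A(\Phi)-\A(T_K\Phi)\|^2/\ell\to0$ in probability for some sequence $K=K_n\to\infty$. Its \emph{sensitivity} is $\E\|\A(\Phi)-\A(T_1\Phi)\|^2$.
\end{definition}

This is a weak requirement, as $K$ may grow arbitrarily slowly. Sensitivity $o(\ell)$ implies stability at scale $\ell$, and a polynomial of degree $D$ with $\E\|\A\|^2=O(n)$ has sensitivity $O(D)$ (Lemma~\ref{lem:sens}).

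\medskip
\noindent\textbf{Freezing implies a discontinuity.}
Let $\F(\Phi)$ be a set of solutions of $\Phi$ that we would like to find. Our substitute for the noisy MMSE is
\begin{equation}\label{eq:pK}
p_K(r):=\sup_{\hat y}\ \PP\big(\|\hat y(T_K\Phi,I)-x\|^2\le r\text{ for some }x\in\F(\Phi)\big).
\end{equation}
The supremum is over all randomized estimators, with no limit on computation. Given $\Phi$ itself, exhaustive search finds an element of $\F(\Phi)$ whenever there is one. We prove that for frozen solutions this ability is lost under very little noise.

\begin{theorem}[Informal: frozen solutions cannot be estimated under noise]\label{thm:informal}
In every nontrivial random CSP of bounded arity, the set of frozen solutions satisfies
\[
p_K(r)=O\big(r/n+K^{-1/2}\big).
\]
Consequently, an algorithm that is stable at scale $n$ finds a frozen solution with probability $o(1)$.
\end{theorem}

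The noisy instance singles out a small ball around the estimate. Reveal the $K$ hidden constraints one at a time, and follow the solutions that remain in this ball. Once they share a frozen set of variables, each further constraint removes all of them with constant probability. So the ball can contain a frozen solution only shortly before it becomes empty. The link between frozen variables and the effect of one more constraint is classical \cite{BBCKW01}, and it underlies the heuristic picture of \cite{KK07}.

This does not yet bound the success probability, because the algorithm could aim for a ball that becomes empty just after the last constraint. The second step shows that such timing is impossible. A constant fraction of the constraints are harmless for any given point of a small ball, and their number fluctuates by $\sqrt K$. Hence the time at which the ball becomes empty is spread out. This adapts the bystander argument by which Wilson \cite{Wil02} bounded the width of the $k$-SAT transition from below. His bystanders are harmless for the whole formula, while ours are defined relative to the estimate.

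\medskip
\noindent\textbf{Applications.}
We apply this argument in three settings.

\medskip
\noindent\textbf{Sparse random CSPs.}
Our main application covers $k$-SAT, NAE-$k$-SAT, $q$-coloring and every other nontrivial model with a fixed distribution of predicates, for every $k$, $q$ and $\alpha$. An algorithm of sensitivity $s\ge1$ outputs a solution frozen at distance $\ell$ with probability $O((s/\ell)^{1/4})$. Thus frozen solutions require degree $\Omega(n)$, which is optimal.

\medskip
\noindent\textbf{XORSAT and uniquely extendible constraints.}
For every $k\ge3$ we determine the exact threshold of stable algorithms and of polynomials of degree $o(n)$. It is the $2$-core threshold. For XORSAT this proves the folklore belief recorded in \cite{YZ26}, and for uniquely extendible constraints it gives an exact threshold for a problem that is NP-complete in the worst case.

\medskip
\noindent\textbf{Binary perceptron.}
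We improve the bound $0.84$ of \cite{GHLS26} to $o(1)$ and extend the range of degrees to $o(n)$. We also show that the solutions found by polynomials of degree $n^{1-\Omega(1)}$ have $\exp(n^{\Omega(1)})$ other solutions nearby.

\section{Main Result: Fragile solutions cannot be estimated under noise}

The general statement needs no assumption on the form of the constraints. It uses two properties of a deterministic set $S\subseteq\Sigma^n$. Below, $c$ denotes a fresh random constraint.

\begin{definition}[Bystanders]
The set $S$ has \emph{$(\pi,\eps)$-bystanders} if there is a set $G$ of constraints such that $\PP(c\in G)\ge\pi>0$ and $\PP(y\notin c\mid c\in G)\le\eps$ for every $y\in S$.
\end{definition}

\begin{definition}[Fragile set]
The set $S$ is \emph{$(t,\gamma)$-fragile} if, with probability at least $\gamma>0$, no point of $S$ satisfies all of $t$ independent fresh constraints.
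\end{definition}

The first property concerns one point of $S$ at a time. A bystander may well be violated by some points of $S$. The second property passes to subsets.

\begin{theorem}\label{thm:main}
Let $r\ge0$ and let $\X\subseteq\Sigma^n$ be deterministic. Suppose that
\begin{enumerate}[(i)]
\item every nonempty subset of $\X$ of diameter at most $4r$ has $(\pi,\eps)$-bystanders;
\item for every $\Phi$ and every $x\in\F(\Phi)$, we have $x\in\X$, and the set of solutions of $\Phi$ within distance $4r$ of $x$ is $(t,\gamma)$-fragile.
\end{enumerate}
Then, for every $1\le K\le m$,
\[
p_K(r)\le\frac t\gamma\Big(\eps+\frac1{2\sqrt{\pi K}}\Big).
\]
\end{theorem}

The proof is in Section~\ref{sec:key}. We pass from estimators to algorithms through the following counterpart of \cite[Theorem 2.1]{YZ26}, in which the target is a set and the error is measured in probability.

\begin{corollary}\label{cor:transfer}
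A $(K,r,\delta)$-stable algorithm $r$-locates an element of $\F(\Phi)$ with probability at most $\delta+p_K(4r)$. In particular, if the hypotheses of Theorem~\ref{thm:main} hold with $4r$ in place of $r$, this probability is at most
\[
\delta+\frac t\gamma\Big(\eps+\frac1{2\sqrt{\pi K}}\Big).
\]
\end{corollary}

\begin{proof}
If $\|\A(\Phi)-x\|^2\le r$ and $\|\A(\Phi)-\A(T_K\Phi)\|^2\le r$, then $\|\A(T_K\Phi)-x\|^2\le4r$. The map $\hat y=\A(T_K\Phi)$ is one of the estimators in \eqref{eq:pK}.
\end{proof}

Each application thus reduces to two computations about a single random constraint.

\section{Applications}

\subsection{Sparse random CSPs}

\begin{definition}\label{def:csp}
Fix $k\ge2$ and a probability distribution on predicates $R\subseteq\Sigma^k$. A random constraint consists of a uniformly random ordered $k$-tuple $(i_1,\dots,i_k)$ of distinct variables, called its \emph{scope}, and an independent predicate $R$. It is satisfied by $x$ if $(x_{i_1},\dots,x_{i_k})\in R$. The model is \emph{nontrivial} if $\PP((\sigma,\dots,\sigma)\notin R)>0$ for every $\sigma\in\Sigma$.
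\end{definition}

Random $k$-SAT, NAE-$k$-SAT, $k$-XORSAT, and the coloring of graphs and hypergraphs are all nontrivial. In a trivial model, some constant assignment solves every instance.

\begin{definition}[Frozen solution]
A variable $i$ is \emph{$\ell$-frozen} in a solution $x$ if $y_i=x_i$ for every solution $y$ within distance $\ell$ of $x$. The solution is \emph{$(\varphi,\ell)$-frozen} if at least $\varphi n$ of its variables are $\ell$-frozen.
\end{definition}

\begin{remark}
For $\ell=\Omega(n)$ these are the rigid variables of \cite{AC08}. For $\ell\to\infty$ they are the variables whose minimal rearrangement diverges in the sense of \cite{Sem08}. Some authors instead require $x_i$ to be preserved along every path of solutions with steps of length at most $\ell$ \cite{Mol18}. Such a variable is also $\ell$-frozen in our sense, so our results cover that definition too.
\end{remark}

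We first state the discontinuity. In this subsection $C$ depends only on $\alpha$ and on the model.

\begin{theorem}\label{thm:jump}
Consider a nontrivial model. Let $\F(\Phi)$ be the set of $(\varphi,\ell)$-frozen solutions, where $2kq/n\le\varphi\le1$. Then, for all $r\le\ell/4$ and $1\le K\le m$,
\[
p_K(r)\le C\varphi^{-k}\big(r/n+K^{-1/2}\big).
\]
\end{theorem}

\begin{remark}
Let $\varphi$ and $\ell/n$ be constants, and suppose that frozen solutions exist with high probability. Take $r/n$ to be a small constant and $K$ a large one. The theorem says that the least achievable squared distance to $\F(\Phi)$ jumps from $0$ to $\Omega(n)$ when $K$ constraints are resampled. This is the analogue of the MMSE jump in \cite{YZ26}, at noise rate $O(1/n)$.
\end{remark}

Together with Corollary~\ref{cor:transfer}, this proves the freezing conjecture for stable algorithms.

\begin{theorem}[Hardness of frozen solutions]\label{thm:freezing}
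Consider a nontrivial model. Fix $\alpha>0$ and $\varphi\in(0,1]$, and let $1\le\ell\le n$.
\begin{enumerate}[(a)]
\item If $\A$ is stable at scale $\ell$ and $r=o(\ell)$, then $\A$ $r$-locates a $(\varphi,\ell)$-frozen solution with probability $o(1)$.
\item Let $n$ be large enough. If $\A$ has sensitivity at most $s$, where $s\ge1$, and if $r\le\ell/16$, then this probability is at most
\[
C\varphi^{-k}\big((s/\ell)^{1/4}+r/n\big).
\]
\end{enumerate}
In particular, for $\ell=\Omega(n)$, no algorithm of degree $o(n)$ with $\E\|\A\|^2=O(n)$ can $o(n)$-locate a $(\varphi,\ell)$-frozen solution with probability bounded away from zero.
\end{theorem}

Both theorems are proved in Section~\ref{sec:sparse}.

\begin{remark}[Sharpness]
Every algorithm with values in $\Sigma^n$, exhaustive search included, has degree at most $m=O(n)$ and sensitivity at most $n$. So the range $o(n)$ cannot be enlarged. Nontriviality cannot be dropped either. For homogeneous linear equations above the $2$-core threshold, the zero assignment is frozen by Lemma~\ref{lem:rigid}, and a constant algorithm outputs it.
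\end{remark}

\begin{remark}[What is not claimed]
The theorem says nothing about unstable algorithms. It also does not say that the output has a trivial whitening core \cite{MMW07}. That notion is used as a proxy for freezing in experiments, but it can be weaker, because core variables may be changed jointly along a cycle of the formula.
\end{remark}

\subsection{XORSAT and uniquely extendible constraints}

When all solutions are frozen, Theorem~\ref{thm:freezing} rules out solving the instance at all. For the following models this gives the exact threshold.

\begin{definition}
A predicate $R\subseteq\Sigma^k$ is \emph{locked} if no two of its tuples differ in exactly one position. It is \emph{uniquely extendible} if any values in any $k-1$ positions extend to exactly one tuple of $R$.
\end{definition}

Uniquely extendible predicates are locked. The basic example is $k$-XORSAT, in which $R=\{z:z_1\oplus\dots\oplus z_k=b\}$ for a uniform bit $b$. For $k\ge3$, the $2$-core threshold is
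\[
\alpha_k:=\min_{\mu>0}\frac{\mu}{k(1-e^{-\mu})^{k-1}} .
\]

\begin{theorem}[Sharp threshold]\label{thm:UE}
Let $k\ge3$ and consider a nontrivial model.
\begin{enumerate}[(a)]
\item Suppose that all predicates are locked and $\alpha>\alpha_k$. An algorithm that is stable at scale $n$ then $o(n)$-locates a solution with probability $o(1)$. This applies in particular to degree $o(n)$ with $\E\|\A\|^2=O(n)$.
\item Suppose that all predicates are uniquely extendible and $\alpha<\alpha_k$. Then some algorithm of sensitivity $o(n)$ outputs a solution with probability $1-o(1)$. Moreover, for every $D=D_n\to\infty$, some algorithm of degree $D$ with $\E\|\A\|^2\le n$ $o(n)$-locates a solution with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:UE}.

\begin{remark}
We have $\alpha_3\approx0.818$, while random $3$-XORSAT is satisfiable up to density about $0.918$ \cite{DM02}. Between these values Gaussian elimination succeeds and every stable algorithm fails. For $k=3$, $q=4$ and uniformly random uniquely extendible predicates, the satisfiability threshold is the same, but the worst-case problem is NP-complete \cite{CM12}.
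\end{remark}

\subsection{The binary perceptron}

\begin{definition}
Let $\Sigma=\{-1,1\}$, and let $U\subsetneq\R$ be a closed set with nonempty interior. A random constraint is a vector $g\sim N(0,I_n)$, and $x$ satisfies it if $n^{-1/2}\sum_ig_ix_i\in U$. A solution is \emph{$(\ell,L)$-secluded} if at most $e^L$ solutions, itself included, lie within distance $\ell$ of it. It is \emph{$\ell$-isolated} if this holds with $L=0$.
\end{definition}

The asymmetric perceptron has $U=[\kappa,\infty)$, and the symmetric one has $U=[-\kappa,\kappa]$. Efficient algorithms solve these models at small densities \cite{KR98,ALS22}. The explanation proposed in \cite{BILSZ15} is that algorithms reach rare dense regions of solutions. In this subsection $C$ and $c_0>0$ depend only on $U$.

\begin{theorem}\label{thm:perc}
Let $\F(\Phi)$ be the set of $(\ell,L)$-secluded solutions, where $L\ge0$. For all $0<r\le\ell/4$ and $1\le K\le m$,
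\[
p_K(r)\le C(L+1)\big(e^{-c_0n/r}+K^{-1/2}\big).
\]
If $U\supseteq[\kappa,\infty)$ for some $\kappa$, and also $r\le n/16$, then $p_K(r)\le C(L+1)K^{-1/10}$.
\end{theorem}

\begin{corollary}\label{cor:perc}
Fix $\alpha>0$.
\begin{enumerate}[(a)]
\item If $\A$ is stable at scale $\ell$ and $r=o(\ell)$, then $\A$ $r$-locates an $\ell$-isolated solution with probability $o(1)$. If $U\supseteq[\kappa,\infty)$, this holds even for $r=\ell/64$.
\item Let $\A$ have sensitivity at most $s$, where $1\le s\le n/\log^5n$, and let $r=n/\log^2n$. With probability $1-o(1)$, every solution that $\A$ $r$-locates has more than
\[
\exp\big(\sqrt{n/s}\,/\log^2n\big)
\]
solutions within distance $16r$.
\end{enumerate}
\end{corollary}

The proofs are in Section~\ref{sec:perc}.

\begin{remark}
In \cite{GHLS26}, stability is defined through a small Gaussian perturbation of all the constraints. By Lemma~\ref{lem:gauss}, stability under any such perturbation of strength $\eta\gg1/n$ implies stability in our sense. Part (b) is a rigorous form of the dense-region picture, although it falls short of the $e^{\Omega(n)}$ nearby solutions predicted in \cite{BILSZ15}.
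\end{remark}

\section{Preliminaries for the Proofs}

Fix the seed of a square-integrable algorithm, and let $\A=\sum_{J\subseteq[m]}\A_J$ be its Efron--Stein decomposition with respect to the constraints \cite[Chapter 8]{OD14}. The components are orthogonal, $\A_J$ depends only on $(c_i)_{i\in J}$, and it has mean zero in each of these constraints. We say that $\A$ has \emph{degree at most $D$} if $\A_J=0$ for all $|J|>D$ and all seeds. This includes polynomials of degree $D$ in the literal indicators of a formula, in the edge multiplicities of a graph, or in the entries of a perceptron matrix. Write $\A^{\le D}=\sum_{|J|\le D}\A_J$.

\begin{lemma}\label{lem:sens}
Let $\A$ be square-integrable, with sensitivity $s$.
\begin{enumerate}[(a)]
\item $\E\|\A(\Phi)-\A(T_K\Phi)\|^2\le Ks$. Hence $\A$ is $(K,r,Ks/r)$-stable for every $r>0$, and it is stable at scale $\ell$ if $s=o(\ell)$.
\item If $\A$ has degree at most $D$, then $s\le2D\,\E\|\A\|^2/m$.
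\item $\E\|\A-\A^{\le D}\|^2\le sm/(2D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_J=\E\|\A_J\|^2$. Given $I$, we have $\E\langle\A(\Phi),\A(T_K\Phi)\rangle=\sum_{J\cap I=\emptyset}W_J$. Therefore
\[
\E\|\A(\Phi)-\A(T_K\Phi)\|^2=2\sum_J\PP(J\cap I\ne\emptyset)\,W_J\le\frac{2K}m\sum_J|J|\,W_J,
\]
with equality for $K=1$. So $s=\frac2m\sum_J|J|W_J$. This gives (b), (c) and the first claim of (a). The rest of (a) follows from Markov's inequality, taking $K\to\infty$ slowly enough that $Ks=o(\ell)$.
\end{proof}

A $1$-Lipschitz map applied to the output does not increase the sensitivity. Our results therefore also cover the usual convention in which a polynomial must have the correct sign, and absolute value at least one, in all but $o(n)$ coordinates. One simply clips each coordinate to $[-1,1]$.

\begin{lemma}\label{lem:gauss}
In the perceptron, view $\Phi$ as an $m\times n$ Gaussian matrix. Let $\widetilde\Phi$ be a copy with entrywise correlation $1-\eta$, where $\eta\le1$ and $\eta m\to\infty$. If $\|\A(\Phi)-\A(\widetilde\Phi)\|^2/\ell\to0$ in probability, then $\A$ is stable at scale $\ell$.
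\end{lemma}

\begin{proof}
The Gaussian kernel is positive definite, so there is a map $\psi$ into a Hilbert space with $\langle\psi(u),\psi(v)\rangle=\exp(-\|u-v\|^2/\ell)$. Put $f=\psi\circ\A$. For any two inputs, the outputs of $\A$ differ by $o(\ell)$ in squared norm, in probability, if and only if those of $f$ differ by $o(1)$ in $L^2$.

Let $V_d$ be the weight of $f$ on Hermite polynomials of degree $d$, and let $K=\lfloor\eta m\rfloor$. A Hermite basis polynomial of degree $d$ involves at most $d$ rows. Since $\min(1,d\eta)\le2(1-(1-\eta)^d)$,
\[
\E\|f(\Phi)-f(T_K\Phi)\|^2\le2\sum_d\min(1,d\eta)V_d\le2\,\E\|f(\Phi)-f(\widetilde\Phi)\|^2\to0 .\qedhere
\]
\end{proof}

Last, we recall the $2$-core of a sparse instance. It is the set of constraints that remain after repeatedly deleting a constraint that contains a variable of degree one. The result does not depend on the order of deletion.

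\begin{fact}[\cite{Mol05,CW06}]\label{fact:core}
Let $k\ge3$, with scopes as in Definition~\ref{def:csp}. If $\alpha<\alpha_k$, the $2$-core is empty with high probability. If $\alpha>\alpha_k$, let $\mu$ be the largest solution of $\mu=k\alpha(1-e^{-\mu})^{k-1}$. Then, with high probability, the $2$-core has $(\alpha(1-e^{-\mu})^k+o(1))n$ constraints, and $(\mu^2e^{-\mu}/2+o(1))n$ variables have degree two in it.
\end{fact}

\section{Proof of the key result: fragility implies a discontinuity}\label{sec:key}

We first show that a set with bystanders has no preferred time at which it becomes empty.

\begin{lemma}\label{lem:slow}
Let $S\subseteq\Sigma^n$ have $(\pi,\eps)$-bystanders, and let $b_1,b_2,\dots$ be independent random constraints. Let $S_j$ be the set of points of $S$ that satisfy $b_1,\dots,b_j$, and put $\theta_j=\PP(S_j\ne\emptyset)$. Then, for all $j\ge1$,
\[
\theta_{j-1}-\theta_j\le\eps+\frac1{2\sqrt{\pi j}} .
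\]
\end{lemma}

\begin{proof}
Let $G$ be the set of bystanders. We may assume that $\PP(b_1\in G)=\pi$, since a larger probability only improves the bound. Put $F=\one\{S_j\neq\emptyset\}$. We estimate $\E[F\mid b_j\in G]$ in two ways.

First condition on $b_1,\dots,b_{j-1}$. If $S_{j-1}$ is nonempty, pick a point in it. Given $b_j\in G$, this point satisfies $b_j$ with probability at least $1-\eps$. Hence
\begin{equation}\label{eq:lower}
\E[F\mid b_j\in G]\ge\theta_{j-1}-\eps .
\end{equation}

Next, $F$ is a symmetric function of $b_1,\dots,b_j$. Let $N=\sum_{i\le j}\one\{b_i\in G\}$. The variances of $F$ and $N$ are at most $1/4$ and $\pi j$, so Cauchy--Schwarz gives
\[
\pi\big(\E[F\mid b_j\in G]-\theta_j\big)=\Cov\big(F,\one\{b_j\in G\}\big)=\frac{\Cov(F,N)}j\le\frac{\sqrt{\pi j}}{2j}.
\]
Divide by $\pi$ and combine with \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
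Fix an estimator. Condition on $I$, on $T_K\Phi$ and on the randomness of the estimator. This determines the estimate $\hat y$ and the set
\[
S=\big\{x\in\X:\ \|x-\hat y\|^2\le r,\ \ x\in c_i\text{ for all }i\notin I\big\}.
\]
The constraints $(c_i)_{i\in I}$ are independent of everything we conditioned on. Call them $b_1,\dots,b_K$, and extend the sequence by fresh constraints $b_{K+1},\dots,b_{K+t}$. We use the notation of Lemma~\ref{lem:slow}, with all probabilities conditional.

If $S$ is empty, the estimator fails. Otherwise $S$ has diameter at most $4r$ by the triangle inequality, so it has $(\pi,\eps)$-bystanders by (i).

Suppose that $\|\hat y-x\|^2\le r$ for some $x\in\F(\Phi)$. Then $x\in S_K$. Every point of $S_K$ is a solution of $\Phi$ within distance $4r$ of $x$. By (ii), the following event therefore holds:
\[
\mathcal E=\{S_K\text{ is nonempty and }(t,\gamma)\text{-fragile}\}.
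\]
The event $\mathcal E$ depends only on $b_1,\dots,b_K$. On it, $S_{K+t}$ is empty with conditional probability at least $\gamma$. Lemma~\ref{lem:slow} now gives
\[
\gamma\,\PP(\mathcal E)\le\PP(S_K\ne\emptyset,\ S_{K+t}=\emptyset)=\theta_K-\theta_{K+t}\le t\Big(\eps+\frac1{2\sqrt{\pi K}}\Big).
\]
Averaging over the conditioning completes the proof.
\end{proof}

\section{Proofs for Sparse Random CSPs}\label{sec:sparse}

\subsection{The discontinuity: Proof of Theorem~\ref{thm:jump}}

Put
\[
\pi_0=(2q)^{-1/\alpha},\qquad\X=\{x\in\Sigma^n:\PP(x\in c)\ge\pi_0\}.
\]
The probability that $\Phi$ has a solution outside $\X$ is at most $q^n\pi_0^m\le2^{-n}$. At this additive cost we replace $\F(\Phi)$ by $\F(\Phi)\cap\X$. We now check the hypotheses of Theorem~\ref{thm:main}.

\emph{Bystanders.} Let $S\subseteq\X$ be nonempty with diameter at most $4r$. Pick $x_0\in S$, and let $G$ be the set of constraints that $x_0$ satisfies. Then $\PP(c\in G)\ge\pi_0$. A point $y\in S$ can violate $c\in G$ only if the scope of $c$ contains a variable on which $y$ and $x_0$ differ. The scope contains such a variable with probability at most $4kr/n$. So $S$ has $(\pi_0,\,4kr/(\pi_0n))$-bystanders.

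\emph{Fragility.} Let $x$ be $(\varphi,\ell)$-frozen. Since $4r\le\ell$, all solutions within distance $4r$ of $x$ agree with $x$ on its $\ell$-frozen variables. At least $\varphi n/q\ge2k$ of these variables take one common value $\sigma$. A fresh scope lies among them with probability at least $(\varphi/2q)^k$. Independently, the predicate rejects $(\sigma,\dots,\sigma)$ with probability at least
\[
p_*:=\min_{\tau\in\Sigma}\PP\big((\tau,\dots,\tau)\notin R\big)>0 .
\]
When both events occur, all of these solutions violate the constraint. So their set is $(1,\,p_*(\varphi/2q)^k)$-fragile.

Theorem~\ref{thm:main} gives
\[
p_K(r)\le\frac{(2q)^k}{p_*\varphi^k}\Big(\frac{4kr}{\pi_0n}+\frac1{2\sqrt{\pi_0K}}\Big)+2^{-n}.
\]
The last term is $O(K^{-1/2})$, because $K\le m$. \qed

\subsection{Hardness for stable algorithms: Proof of Theorem~\ref{thm:freezing}}

(a) By the definition of stability at scale $\ell$, there are $K\to\infty$ and $r'=o(\ell)$ such that $\A$ is $(K,r',o(1))$-stable. We may take $r'\ge r$. For large $n$ we have $4r'\le\ell/4$. By Corollary~\ref{cor:transfer} and Theorem~\ref{thm:jump}, the success probability is at most
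\[
o(1)+C\varphi^{-k}\big(4r'/n+K^{-1/2}\big)=o(1).
\]

(b) Put $u=(s/\ell)^{1/4}$. We may assume $u\le1$, as otherwise the bound is trivial. Take
\[
K=\lceil u^{-2}\rceil,\qquad r'=\max(r,\,u\ell/16).
\]
Then $K\le2u^{-2}\le2\sqrt n\le m$ for large $n$, and $4r'\le\ell/4$. By Lemma~\ref{lem:sens}(a), $\A$ is $(K,r',\delta)$-stable with $\delta=Ks/r'\le32u$. The success probability is therefore at most
\[
32u+C\varphi^{-k}\big(4r/n+u/4+u\big).
\]
This is the claimed bound, after enlarging $C$. The final statement of the theorem follows from (a) and Lemma~\ref{lem:sens}(a),(b). \qed

\section{Proofs for Uniquely Extendible Constraints}\label{sec:UE}

\subsection{Above the threshold: Proof of Theorem~\ref{thm:UE}(a)}

A set $W$ of variables is a \emph{stopping set} if no scope has exactly one of its positions in $W$. For locked predicates, the set on which two solutions differ is a stopping set. Hence the next lemma shows that, with high probability, every solution is $(\varphi,\varphi n)$-frozen. Theorem~\ref{thm:UE}(a) then follows from Theorem~\ref{thm:freezing}(a).

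Statements of this kind are known for XORSAT \cite{IKKM15,AM15}, and the first moment computation is standard for LDPC codes \cite{OVZ05}. We include a proof of the form that we need.

\begin{lemma}\label{lem:rigid}
Let $k\ge3$ and $\alpha>\alpha_k$. There is $\varphi>0$ such that, with high probability, at least $\varphi n$ variables belong to no stopping set of size at most $\varphi n$.
\end{lemma}

\begin{proof}
Let $d_v$ be the degree of $v$ in the $2$-core. Let $N=\sum_vd_v$ be the number of positions in the core scopes, and let $n_2=|\{v:d_v=2\}|$. By Fact~\ref{fact:core},
\[
\frac{2(k-1)n_2}N\longrightarrow\lambda(\mu):=\frac{(k-1)\mu}{e^\mu-1}\qquad\text{in probability.}
\]
The function $\lambda(\cdot)$ decreases strictly from $k-1$ to $0$. The logarithmic derivative of $\mu/(1-e^{-\mu})^{k-1}$ equals $(1-\lambda(\mu))/\mu$. So the minimum defining $\alpha_k$ is attained where $\lambda(\mu)=1$, and for $\alpha>\alpha_k$ the largest solution $\mu$ satisfies $\lambda(\mu)<1$. We conclude that there are constants $a>0$ and $\lambda\in(0,1)$ for which, with high probability,
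\begin{equation}\label{eq:good}
n_2\ge an,\qquad2(k-1)n_2\le\lambda N .
\end{equation}

Consider for the moment the model in which all $km$ positions are filled independently and uniformly, with degrees counted with multiplicity. Our model is this one conditioned on having no repetition within a scope, an event whose probability is bounded below.

Condition on the set of core constraints, on all other scopes, and on degrees $(d_v)$ that satisfy \eqref{eq:good}. Rearranging the variables among the $N$ core positions changes neither the set of core constraints nor the degrees, since the same sequence of deletions remains valid. So the arrangement is uniformly random.

Let $X_j$ count the sets $W$ of core variables with $\sum_{v\in W}d_v=j$ that are stopping sets of the core. For $0<w\le1$, the number of sets with total degree $j$ is at most
\[
w^{-j}\prod_{v:\,d_v\ge2}(1+w^{d_v})\le w^{-j}\exp(n_2w^2+Nw^3).
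\]
Each such set occupies a uniformly random $j$-subset of the $N$ positions. For $0<z\le1$, the number of $j$-subsets that meet no scope exactly once is at most
\[
z^{-j}\big((1+z)^k-kz\big)^{N/k}\le z^{-j}\exp\Big(\frac{k-1}2Nz^2+2^kNz^3\Big).
\]
Let $1\le j\le\beta N$ for a small constant $\beta>0$, and choose
\[
w^2=\frac{(k-1)j}{\lambda N},\qquad z^2=\frac j{(k-1)N}.
\]
By \eqref{eq:good}, each of the two exponents is at most $j/2+O(j\sqrt\beta)$. Also $(wz)^{-j}=(N\sqrt\lambda/j)^j$. Using $\binom Nj\ge(1-\beta)^jN^j/j!$ and $j!\le e\sqrt j\,(j/e)^j$, we obtain
\[
\E X_j\le e\sqrt j\,\big(\sqrt\lambda\,e^{O(\sqrt\beta)}\big)^j\le e\sqrt j\,\lambda^{j/4},
\]
provided that $\beta$ is small enough. Thus $\sum_{j\le\beta N}j\,\E X_j=O(1)$.

By Markov's inequality, except with probability $O(n^{-1/2})$, at most $\sqrt n$ core variables lie in a stopping set of the core of total degree at most $\beta N$. Conditioning on the absence of repetitions multiplies this probability by $O(1)$. Since \eqref{eq:good} holds with high probability in our model, so does this conclusion.

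Finally, the sum of the squared degrees in $\Phi$ is at most $C_1n$ with high probability, for a constant $C_1$, because its mean and variance are both $O(n)$. By Cauchy--Schwarz, a set of at most $\varphi n$ variables then has total core degree at most $\sqrt{\varphi C_1}\,n$. This is at most $\beta N$ for small $\varphi$, as $N\ge2an$. The core variables of a stopping set of $\Phi$ form a stopping set of the core. So at least $an-\sqrt n$ variables lie in no stopping set of size at most $\varphi n$, and we may take $\varphi\le a/2$.
\end{proof}

\subsection{Below the threshold: Proof of Theorem~\ref{thm:UE}(b)}

We use parallel peeling. In each round, delete every constraint that contains a variable of current degree one, and call the first such variable in its scope its \emph{pivot}. Any other variable of a deleted constraint is either not a pivot, or the pivot of a constraint deleted in a strictly later round.

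Give all non-pivots a fixed default value. Then process the rounds in reverse order, and set each pivot to the unique value that satisfies its constraint. Call the resulting assignment $x(\Phi)$. It satisfies all deleted constraints, so by Fact~\ref{fact:core} it is a solution with high probability. Let $x^t(\Phi)$ be defined in the same way from the first $t$ rounds only.

In this subsection, neighborhoods are taken in the variable--constraint incidence graph. Comparison with a branching process shows that the number of variables within $R$ steps of a given constraint has second moment at most $e^{O(R)}$, uniformly in $n$. The value $x^t_v$ depends only on the neighborhood of $v$ of radius $O(t)$. Therefore $x^t$ has sensitivity at most $C^t$ for $t\ge1$, with $C=C(k,\alpha)$.

We next compare $x^t$ with $x$. The computation of $x_v$ follows constraints of strictly increasing rounds. Hence $x_v=x_v^t$ unless some constraint within $2t+1$ steps of $v$ survives $t$ rounds. The neighborhood of a constraint converges locally to a tree in which each variable has $\mathrm{Poisson}(k\alpha)$ further constraints. So for fixed $t$, a given constraint survives $t$ rounds with probability tending to $y_t^k$, where
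\[
y_0=1,\qquad y_{t+1}=1-\exp(-k\alpha y_t^{k-1}).
\]
A positive fixed point $y$ would give $\alpha=\mu/(k(1-e^{-\mu})^{k-1})\ge\alpha_k$, with $\mu=k\alpha y^{k-1}$. So $y_t$ decreases to $0$. The decay is doubly exponential, because $y_{t+1}\le k\alpha y_t^2$. Summing over constraints and using Cauchy--Schwarz gives
\[
\limsup_{n\to\infty}\frac1n\E\|x-x^t\|^2\le\eps_t:=\alpha\,y_t^{k/2}e^{O(t)},\qquad\text{and}\qquad\eps_t\to0\text{ as }t\to\infty .
\]

By the triangle inequality for Hamming distance, $x$ has sensitivity at most $(2\eps_t+o(1))n+C^t$ for every $t$. Its sensitivity is therefore $o(n)$.

For the second claim take $\A=x^{\le D}$, so that $\E\|\A\|^2\le\E\|x\|^2=n/2$. This is the best approximation of $x$ of degree $D$. By Lemma~\ref{lem:sens}(c),
\[
\E\|x-\A\|^2\le\E\|x-(x^t)^{\le D}\|^2\le(2\eps_t+o(1))n+C^tm/D .
\]
Letting $n\to\infty$ and then $t\to\infty$ shows that the left side is $o(n)$. Markov's inequality finishes the proof. \qed

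\section{Proofs for the Binary Perceptron}\label{sec:perc}

\subsection{The discontinuity: Proof of Theorem~\ref{thm:perc}}

We apply Theorem~\ref{thm:main} with $\X=\{-1,1\}^n$. Let $Z$ denote a standard normal variable.

\emph{Fragility.} Each assignment violates a fresh constraint with probability $q_0=\PP(Z\notin U)>0$. Take $t=\lceil(L+1)/q_0\rceil$. In a set of at most $e^L$ assignments, the expected number that satisfy $t$ fresh constraints is at most $e^L(1-q_0)^t\le e^{-1}$. So such a set is $(t,1/2)$-fragile. Since $4r\le\ell$, hypothesis (ii) holds.

\emph{Bystanders.} Let $S$ be nonempty with diameter at most $4r$. Fix $x\in S$ and put $h=n^{-1/2}\sum_ig_ix_i$. If $y\in S$ is at distance $d\le4r$ from $x$, then
\[
n^{-1/2}\sum_ig_iy_i=\rho h+\sqrt{1-\rho^2}\,Z,\qquad\rho=1-2d/n,
\]
with $Z$ independent of $h$. Here $1-\rho\le8r/n$ and $1-\rho^2\le16r/n$.

Choose $a\in\R$ and $\tau>0$ with $[a-3\tau,a+3\tau]\subseteq U$, and let $G=\{|h-a|\le\tau\}$. Its probability is a positive constant. We may assume that $8r(|a|+\tau)\le\tau n$, since otherwise the claimed bound is trivial for large $C$. On $G$ we then have $|\rho h-a|\le2\tau$. So $y$ violates the constraint only if $\sqrt{1-\rho^2}\,|Z|>\tau$, and we can take
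\[
\eps=2\exp\big(-\tau^2n/(32r)\big).
\]
Theorem~\ref{thm:main} gives the first bound.

Now let $U\supseteq[\kappa,\infty)$ and $r\le n/16$, so that $\rho\ge1/2$. For $u\ge0$ let $G=\{h\ge2|\kappa|+2u\}$. On $G$ we have $\rho h\ge\kappa+u$, so a violation requires $Z<-u$. Hence we can take $\eps=e^{-u^2/2}$. Integrating the normal density over an interval of length one gives
\[
\PP(G)\ge\tfrac13\exp\big(-(2u+2|\kappa|+1)^2/2\big)\ge c_1e^{-4u^2},
\]
where $c_1>0$ depends only on $\kappa$. With $u^2=(\log K)/5$, both $\eps$ and $(\PP(G)K)^{-1/2}$ are $O(K^{-1/10})$. Theorem~\ref{thm:main} gives the second bound. \qed

\subsection{Hardness for stable algorithms: Proof of Corollary~\ref{cor:perc}}

(a) Choose $K\to\infty$ and a positive $r'=o(\ell)$, with $r'\ge r$, such that $\A$ is $(K,r',o(1))$-stable. Apply Corollary~\ref{cor:transfer} and the first bound of Theorem~\ref{thm:perc} with $L=0$. The success probability is at most
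\[
o(1)+C\big(e^{-c_0n/(4r')}+K^{-1/2}\big)=o(1).
\]
If $U\supseteq[\kappa,\infty)$, take $r'=\ell/64$ instead. Then $4r'\le\min(\ell/4,n/16)$, and the second bound gives $o(1)+CK^{-1/10}=o(1)$.

(b) Take
\[
\ell=16r,\qquad L=\sqrt{n/s}\,/\log^2n,\qquad K=\lceil n/(s\log^3n)\rceil .
\]
Then $\log^2n\le K\le m$ for large $n$. By Lemma~\ref{lem:sens}(a), $\A$ is $(K,r,2/\log n)$-stable. The probability that it $r$-locates an $(\ell,L)$-secluded solution is therefore at most
\[
\frac2{\log n}+C(L+1)\Big(e^{-c_0(\log^2n)/4}+K^{-1/2}\Big)=O\big(\log^{-1/2}n\big).
\]
This is the claim. \qed

\end{document}
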